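\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\X}{\mathcal X}
\newcommand{\U}{\mathcal U}
\newcommand{\T}{\mathcal T}
\newcommand{\D}{\mathcal D}
\newcommand{\e}{\mathrm e}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\diag}{diag}
\allowdisplaybreaks

\title{The $N$-component defocusing nonlinear Schr\"odinger equation on a nonzero background: inverse scattering in the energy space}
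\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct an inverse scattering transform (IST) for the $N$-component defocusing nonlinear Schr\"odinger equation on a nonzero background, valid for every $N$ and every initial condition of finite energy. The field need not have limits at infinity, and nothing is assumed about its spectrum. We prove that:
(i) the two Weyl functions of the scattering problem map the energy space bijectively onto an explicit set of spectral data;
(ii) the energy is given by an exact trace formula with nonnegative terms;
and (iii) the solution is recovered at all times from a Riemann--Hilbert problem which is always uniquely solvable.
The main new tool is a ``companion'' of the Weyl function, which encodes its continuation through the spectral gap. As applications, we bound the soliton content of a field sharply by its energy, and we determine exactly which sequences occur as dark-bright eigenvalues.
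\end{abstract}

\section{Introduction}

The defocusing vector nonlinear Schr\"odinger (VNLS) equation is an integrable model for multicomponent condensates and for polarized light. When the background amplitude is nonzero it can be scaled to one, and the equation reads
\begin{equation}\label{vnls}
iq_t+q_{xx}-2(|q|^2-1)q=0,\qquad q:\R^2\to\C^N .
\end{equation}
Its Hamiltonian and its natural phase space are
\[
E(q)=\int_\R\big(|q_x|^2+(|q|^2-1)^2\big)\,dx,\qquad
\X=\{q\in H^1_{\loc}(\R;\C^N):E(q)<\infty\}.
\]
A field in $\X$ satisfies $|q|\to1$ as $x\to\pm\infty$, but its phase and polarization need not converge. An example is $q=(\cos\vartheta,\sin\vartheta,0,\dots,0)^T$ with $\vartheta=(1+x^2)^{1/8}$. Equation \eqref{vnls} has the Lax pair
\begin{gather}
\phi_x=(-ikJ+Q)\phi,\qquad
\phi_t=\big(2ik^2J-iJ(Q_x-Q^2+1)-2kQ\big)\phi,\label{lax}\\
J=\begin{pmatrix}1&0\\0&-I\end{pmatrix},\qquad
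Q=\begin{pmatrix}0&q^\dagger\\ q&0\end{pmatrix},\nonumber
\end{gather}
whose first half is the scattering problem.

For fields that tend quickly to constant vectors $q_\pm$, the inverse scattering transform (IST) goes back to \cite{ZS,FT} when $N=1$ and to \cite{PAB,BK} when $N=2$. Meromorphic eigenfunctions for general $N$ were constructed in \cite{PBT}. Biondini, Kraus and Prinari \cite{BKP} then developed the IST for $N=3$. They take $q_\pm$ parallel and $(1+|x|)(q-q_\pm)\in L^1(\R^\pm)$, and they exclude real spectral singularities. Their treatment of the discrete spectrum is for finitely many simple eigenvalues, with certain analytic minors of the scattering matrix assumed to vanish. The construction was extended to $N\ge4$ in \cite{LSG}. For $N=2$, non-parallel limits were treated in \cite{ABP} and long-time asymptotics in \cite{GZW}. All of these works start from Jost solutions, so they need the limits $q_\pm$ and an integrable approach to them.

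More is known in the scalar case. Koch and Liao \cite{KL} defined a renormalized transmission coefficient on the energy space and proved trace formulae for it. Kotani, Wang, Xu and Zhang \cite{KWXZ} constructed the flow without decay assumptions from Weyl functions that have high-energy expansions. Necessary and sufficient spectral conditions for a class of potentials were obtained from sum rules by Killip and Simon \cite{KS1,KS2} for Jacobi and Schr\"odinger operators, and by Eckhardt and Kostenko \cite{EK} for strings and certain $2\times2$ Dirac systems. To our knowledge, no spectral characterization of $\X$ is available, and for $N\ge2$ there is no scattering theory on $\X$.

The difficulty specific to $N\ge2$ comes from the dark-bright solitons. They are not eigenvalues of the self-adjoint Lax operator. They lie on a second sheet, reached through the spectral gap, so a sum rule must control an analytic continuation as well as a spectral measure.

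We combine three ideas. The first, which is new, is to describe this continuation by a bounded row vector, the \emph{companion} of the Weyl function. The Weyl function and its companion together take values in a convex set, and this makes the description stable under translations and limits. The second is the Killip--Simon method of step-by-step sum rules and semicontinuity. We apply it to the Riccati equation, in the spirit of layer stripping \cite{SW}, and we regularize the energy at an imaginary spectral parameter as in \cite{KL}. The third is to keep the contour of the Riemann--Hilbert problem (RHP) away from the spectrum, as in the robust IST of Bilman and Miller \cite{BM} and in \cite{KWXZ}. Our sum rule supplies the estimates that this requires for finite-energy data.

We obtain the following results for every $N$:
(i)~a bijection between $\X$ and an explicit set of spectral data, with an exact trace formula (Theorem~\ref{t:main});
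(ii)~the solution of the initial-value problem on all of $\X$ through a uniquely solvable RHP (Theorem~\ref{t:rhp});
(iii)~a sharp bound on the dark and dark-bright eigenvalues (Corollary~\ref{c:LT});
and (iv)~for $N\ge2$, a characterization of all dark-bright spectra (Corollary~\ref{c:all}).

Throughout, $*$ is complex conjugation, $\dagger$ is the adjoint, and $|\cdot|$ is the Euclidean norm. For functions of $k$, $H^p$ is the Hardy space of the upper half-plane $\C^+$; we use its standard theory \cite{Ga}. A scalar, row or column function is a \emph{Schur function} if it is analytic in $\C^+$ with norm at most one. We write $\Sigma=\{k\in\R:|k|>1\}$ and call $(-1,1)$ the \emph{gap}. Values on $\R$ are boundary values from $\C^+$. All proofs are collected in the appendix.

\section{Direct problem}

\subsection{Uniformization and Weyl functions}

On $\C\setminus\overline\Sigma$ let $\lambda=(k^2-1)^{1/2}$ with $\Im\lambda>0$, and let $z=k+\lambda$. Then $2k=z+1/z$ and $z(k^*)=1/z(k)^*$. The half-plane $\C^+$, the gap and $\C^-$ are mapped onto the parts $|z|>1$, $|z|=1$ and $|z|<1$ of the upper half $z$-plane. On $\Sigma$ we have $k\lambda>0$.

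\begin{lemma}\label{l:weyl}
Let $q\in L^2_{\loc}$ on $\R$ or on $(-\infty,0]$. For $k\in\C^+$ the equation
\begin{equation}\label{ric}
m_x=q+2ikm-(q^\dagger m)m
\end{equation}
has exactly one solution $m(x,k)\in\C^N$ with $|m|\le1$ for all $x$. It is analytic in $k$, and $|m|<1$. The vector $\binom1m$ spans the values at $x$ of the solutions of the scattering problem that are square integrable near $-\infty$. Convergence of $q$ in $L^1_{\loc}$ implies locally uniform convergence of $m$. Finally, $2\eta\,m(\cdot,i\eta)\to q$ in $L^2_{\loc}$ as $\eta\to\infty$.
\end{lemma}

The left Weyl function is the column $m_-=m$. Let $\tilde m$ be the left Weyl function of $\tilde q(x)=-q^*(-x)$. The right Weyl function is the row $m_+(x,k)=\tilde m(-x,k)^T$. The vector $(1,m_+)^\dagger$ spans the values of the solutions at $k^*$ that are square integrable near $+\infty$. Every statement about $m_-$ transfers to $m_+$ by this reflection.

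Our spectral data are $m_\pm(k)=m_\pm(0,k)$. If $q$ is a constant unit vector $e$, then $m_-=ie/z$ and $m_+=-ie^\dagger/z$. The next lemma is a consequence of a theorem of Sakhnovich \cite{Sa}.

\begin{lemma}\label{l:inv}
The function $m(0,\cdot)$ determines $q\in L^2_{\loc}$ on $(-\infty,0]$. Every Schur column in $H^2$ equals $m(0,\cdot)$ for some such $q$.
\end{lemma}

\subsection{Companions and continuation through the gap}

Let $\U$ be the set of scalar Schur functions that continue analytically across the gap and have modulus one there. For $f\in\U$, the Cauchy--Riemann equations show that $d\arg f$ is a nonnegative measure on the gap.

\begin{definition}
A \emph{companion} of a Schur column $m$ is a Schur row $n$ such that $s:=nm\in\U$ and
\begin{equation}\label{lie}
|n|^2-|s|^2\le1-|m|^2\qquad\text{in }\C^+ .
\end{equation}
It is \emph{reduced} if equality holds a.e.\ on $\Sigma$ and the entries of $n$ have no nonconstant common inner factor. We call $m$ \emph{admissible} if $m\in H^2$, $|m|<1$ a.e.\ on $\Sigma$, and $m$ has a companion. For rows, the same terms refer to the transposes.
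\end{definition}

For example, $e^\dagger$ is a reduced companion of $ie/z$.

\begin{lemma}\label{l:comp}
(i) If $n$ is a companion of $m$, both continue analytically across the gap, where $|m|=1$ and $n=sm^\dagger$. Moreover, $m$ extends meromorphically to $\C\setminus\overline\Sigma$ by
\begin{equation}\label{ext}
m(k^*)=n(k)^\dagger/s(k)^*,\qquad k\in\C^+ .
\end{equation}
(ii) If $m,n\in H^\infty$ satisfy $|m|\le1$, $|n|\le1$ and \eqref{lie} a.e.\ on $\R$, they satisfy them in $\C^+$.

\noindent(iii) An admissible $m$ has a reduced companion $n$, unique up to a unimodular constant. Every companion equals $fn$ for some $f\in\U$.
\end{lemma}

\subsection{A sum rule on the half line}

Fix $\kappa>0$ and let $\tau=\kappa+\sqrt{1+\kappa^2}$, so that $z(i\kappa)=i\tau$ and $2\kappa=\tau-1/\tau$. The function $M(x)=\tau\,m(x,i\kappa)$ is a smoothed version of $q$. It satisfies $|M|<\tau$ and
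\begin{equation}\label{M}
M_x=\tau(q-M)-(q^\dagger M-1)M/\tau .
\end{equation}
We define a regularized energy density by
\[
\rho_\kappa=|q-M|^2+\frac{(|M|^2-1)^2}{\tau^2-|M|^2}.
\]
On the spectral side, let
\[
\omega(k)=\frac{k\lambda}{k^2+\kappa^2},\qquad
W(k)=\int_{|k|}^1\frac{\xi\sqrt{1-\xi^2}}{\xi^2+\kappa^2}\,d\xi\quad(-1\le k\le1).
\]
For a companion $n$ of $m$, put
\begin{align*}
S(m,n)&=\frac1\pi\int_\Sigma\omega\log\frac1{1-|m|^2}\,dk+\frac1\pi\int_{-1}^1W\,d\arg s\ \in[0,\infty],\\
K(m,n)&=S(m,n)+\kappa\log\big(1-|m(i\kappa)|^2\big)-c_\kappa ,
\end{align*}
where the constant $c_\kappa$ is fixed by $K(ie/z,e^\dagger)=0$. If $S(m,n)<\infty$, then $m$ is admissible. By Lemma~\ref{l:comp}(iii), the reduced companion minimizes $S$ and $K$.

\begin{theorem}[Half-line sum rule]\label{t:half}
Let $q\in L^2_{\loc}((-\infty,0])$ and $m=m(0,\cdot)$. Then $\int_{-\infty}^0\rho_\kappa\,dx<\infty$ if and only if $m$ has a companion with $S<\infty$. In that case the reduced companion $n$ satisfies
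\[
\int_{-\infty}^0\rho_\kappa\,dx=K(m,n).
\]
\end{theorem}

\section{Scattering coefficients and discrete spectrum}

\subsection{Scattering coefficients}

Let $m_-$ be an admissible column and $m_+$ an admissible row, with reduced companions $n_-$ (a row) and $n_+$ (a column). Put $s_-=n_-m_-$, $s_+=m_+n_+$ and $g=m_+m_-$. We define
\begin{equation}\label{asigma}
a=\frac{|1-g|}{\sqrt{(1-|m_-|^2)(1-|m_+|^2)}}\quad\text{on }\Sigma,\qquad
\sigma=\frac{s_-s_+-n_-n_+}{1-g}\quad\text{in }\C^+ .
\end{equation}
The pair $(m_-,m_+)$ determines $\sigma$ up to a constant phase. Let $k_j$ be the zeros of $1-g$ in the gap.

\begin{lemma}\label{l:sigma}
We have $a\ge1+\frac12|m_--m_+^\dagger|^2$ a.e.\ on $\Sigma$, and $\sigma\in\U$. The zeros $k_j$ are simple. On the gap,
\begin{equation}\label{phase}
d\arg s_-+d\arg s_+-2\,d\arg(1-g)=d\arg\sigma+2\pi\sum\nolimits_j\delta_{k_j},
\end{equation}
where $\arg(1-g)\in[-\pi/2,\pi/2]$.
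\end{lemma}

\subsection{Discrete spectrum}

By \eqref{ext}, $m_\pm$ are meromorphic in the upper half $z$-plane. Near any point we can therefore choose an analytic nonvanishing column $u$ proportional to $\binom1{m_-}$, and an analytic nonvanishing row $w$ proportional to $(1,-m_+)$.

\begin{definition}\label{d:disc}
The \emph{discrete eigenvalues} $z_n$ are the zeros of $wu$ in $\Im z>0$, counted with multiplicity. They are \emph{dark} if $|z_n|=1$ and \emph{dark-bright} if $|z_n|<1$.
\end{definition}

\begin{lemma}\label{l:disc}
There are no discrete eigenvalues with $|z|>1$. The dark eigenvalues are the points $z(k_j)$, and they are simple. The dark-bright eigenvalues are the points $1/z(k)^*$ with $k\in\C^+$ and $\sigma(k)=0$, with the same multiplicities.
\end{lemma}

\begin{remark}\label{r:jost}
In the setting and notation of \cite{BKP}, we may take the Jost solutions $u=\phi_{-,1}(z)$ and $w=\phi_{+,1}(z^*)^\dagger J$. The first symmetry of \cite{BKP} gives $wu=(1-z^{-2})a_{11}(z)$, and $\phi_{\pm,1}^\dagger J\phi_{\pm,1}=1-z^{-2}$ for real $z$. Hence $a=|a_{11}|$ on $\Sigma$, and the $z_n$ are the zeros of $a_{11}$.
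\end{remark}

\section{Inverse problem}

\subsection{Trace formula and characterization of the spectral data}

Let $\D$ be the set of admissible pairs $(m_-,m_+)$ for which
\begin{equation}\label{T}
\T(m_-,m_+)=\frac8\pi\int_\Sigma k\lambda\log a\,dk
+\frac4{3\pi}\int_{-1}^1(1-k^2)^{3/2}\,d\arg\sigma+\frac83\sum_j(1-k_j^2)^{3/2}
\end{equation}
is finite. All three terms are nonnegative by Lemma~\ref{l:sigma}. The definition of $\D$ makes no reference to a potential.

\begin{theorem}\label{t:main}
For every $N\ge1$, the map $q\mapsto(m_-,m_+)$ is a bijection from $\X$ onto $\D$, and
\[
E(q)=\T(m_-,m_+).
\]
\end{theorem}

To separate the contribution of the solitons, let $\sigma_0$ be $\sigma$ divided by its Blaschke product, and let
\[
\varepsilon(z)=2\Im z-\tfrac23\Im(z^3)=2\Im z\,\big(1-(\Re z)^2+\tfrac13(\Im z)^2\big).
\]
This is positive when $\Im z>0$ and $|z|\le1$.

\begin{corollary}\label{c:LT}
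For every $q\in\X$,
\[
E(q)=\sum_n\varepsilon(z_n)+\frac8\pi\int_\Sigma k\lambda\log a\,dk+\frac4{3\pi}\int_{-1}^1(1-k^2)^{3/2}\,d\arg\sigma_0 ,
\]
where the sum runs over all discrete eigenvalues. In particular, $\sum_n\varepsilon(z_n)\le E(q)$.
\end{corollary}

The trace formula also controls the Weyl functions near the real axis.

\begin{corollary}\label{c:bounds}
If $E(q)\le E_0$, then $\|m_\pm\|_{H^2}\le C$ and $|k\,m_\pm(k)|\le C(1+(\Im k)^{-1/2})$ in $\C^+$, where $C$ depends only on $E_0$.
\end{corollary}

\subsection{Riemann--Hilbert problem and reconstruction formula}

The Cauchy theory that we need is standard; see \cite{Zh,Gal} for $N=1$ and \cite{KMM} for a coupled system. We call a solution \emph{regular} if it is smooth and each of its derivatives is bounded on $\R\times[-T,T]$ for every $T$.

\begin{proposition}\label{p:cauchy}
For $q_0\in\X$, equation \eqref{vnls} has a unique solution with $q(\cdot,0)=q_0$ and $q-q_0\in C(\R;H^1(\R))$. Its energy is conserved. It is a locally uniform limit of regular solutions with uniformly bounded energy.
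\end{proposition}

Let $\Gamma=\Gamma_+\cup\Gamma_-$, where
\[
\Gamma_\pm=\{k:\Im k=\pm(1+(\Re k)^2)^{-1/2}\}.
\]
Let $\Omega_+$, $\Omega_0$ and $\Omega_-$ be the regions above, between and below these curves. We orient $\Gamma$ so that $\Omega_\pm$ lie on its left. The subscripts ``out'' and ``in'' denote boundary values from $\Omega_\pm$ and from $\Omega_0$. Given $(m_-,m_+)\in\D$, put
\begin{gather*}
Y(k)=\begin{pmatrix}1&m_+(k)\\ m_-(k)&I\end{pmatrix},\qquad Y(k^*)=Y(k)^\dagger\qquad(k\in\C^+),\\
\Theta=\big(-kx+(2k^2-1)t\big)J,\qquad V=\e^{i\Theta}\,Y\,\e^{-i\Theta}.
\end{gather*}
For fixed $(x,t)$ the matrices $\e^{\pm i\Theta}$ are bounded on $\overline\Omega_0$. By Corollary~\ref{c:bounds}, $Y-I=O(|k|^{-1/2})$ in $\overline\Omega_\pm$. Also $V-I\in L^2(\Gamma)$, because arclength on $\Gamma_+$ is a Carleson measure.

The RHP is to find a matrix function
\begin{equation}\label{rhp}
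\Psi=I+\mathcal Cf,\quad f\in L^2(\Gamma),\qquad\text{such that}\quad\Psi_{\out}=\Psi_{\inn}V\ \text{ on }\Gamma,
\end{equation}
where $\mathcal Cf(k)=\frac1{2\pi i}\int_\Gamma f(\xi)(\xi-k)^{-1}d\xi$. Equivalently, $f$ solves the linear integral equation
\begin{equation}\label{sie}
f-(\mathcal C_{\inn}f)(V-I)=V-I .
\end{equation}

\begin{theorem}\label{t:rhp}
Let $q_0\in\X$ have data $(m_-,m_+)$. For every $(x,t)\in\R^2$, the operator on the left of \eqref{sie} is invertible on $L^2(\Gamma)$, so the RHP has exactly one solution $\Psi(x,t,k)$. The solution of \eqref{vnls} with initial condition $q_0$ is given by
\begin{equation}\label{rec}
Q(x,t)=\Psi_x(x,t,0)\,\Psi(x,t,0)^{-1}.
\end{equation}
The function $a$ and the discrete eigenvalues of $q(\cdot,t)$, with their multiplicities, do not depend on $t$.
\end{theorem}

No residue conditions appear in \eqref{rhp}. All eigenvalues and spectral singularities are carried by the analytic matrix $Y$.

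\section{Solitons and comparison with the scalar equation}

\subsection{Soliton content of finite-energy fields}

Let $z_1=\xi+i\nu=|z_1|\e^{i\alpha}$ with $\nu>0$ and $|z_1|\le1$, and let $e_1,e_2$ be orthonormal. Up to constant phases and a translation, the soliton with eigenvalue $z_1$ is, at $t=0$ \cite{ZS,BKP},
\[
q=\sqrt{1-|z_1|^2}\,\sin\alpha\;\e^{i\xi x}\operatorname{sech}(\nu x)\,e_1+\big(\cos\alpha-i\sin\alpha\tanh(\nu x)\big)e_2 .
\]
Integration gives $\int(|q|^2-1)^2dx=\frac43\nu^3$ and $\int|q_x|^2dx=2\nu(1-\xi^2)-\frac23\nu^3$. Thus $E(q)=\varepsilon(z_1)$. For $N\ge2$ the weight $\varepsilon$ in Corollary~\ref{c:LT} therefore cannot be increased at any point. The surjectivity in Theorem~\ref{t:main} shows that there is no other restriction on the dark-bright eigenvalues.

\begin{corollary}\label{c:all}
Let $N\ge2$. For every $B\in\U$ with $\int_{-1}^1(1-k^2)^{3/2}d\arg B<\infty$, some $q\in\X$ has $\sigma=z^{-4}B$. In particular, a sequence $z_n$ in the open upper half of the unit disk, with repetitions allowed, is the sequence of dark-bright eigenvalues of some $q\in\X$ if and only if $\sum_n\varepsilon(z_n)<\infty$.
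\end{corollary}

So finite-energy fields can have eigenvalues of any multiplicity, infinitely many eigenvalues accumulating on the continuous spectrum, and singular inner factors in $\sigma$. Theorem~\ref{t:rhp} covers all of these.

\subsection{The scalar case}

If $N=1$, then $m$ has a companion exactly when $m\in\U$, and the reduced companion is $n=1$. Hence $\sigma=-1$, and the middle term of \eqref{T} vanishes. The trace formula then takes the form known from \cite{FT,KL}, and Theorem~\ref{t:main} adds its converse. The middle term is thus the contribution of the vector structure.

\section{Concluding remarks}

1. Every potential in the class of \cite{BKP} with $q_x\in L^2$ belongs to $\X$. For these potentials our results remove the restrictions on the spectrum. Potentials of that class with $q_x\notin L^2$ are not covered by Theorems~\ref{t:main} and~\ref{t:rhp}.

2. Our data are Weyl functions, not reflection coefficients and norming constants. The latter are defined through Jost solutions, which are unavailable for general $q\in\X$. We do not obtain the trace formula for the non-principal minors asked for in \cite{BKP}; these minors are not needed here.

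3. It would be interesting to identify the term containing $\sigma_0$ in Corollary~\ref{c:LT} in the long-time behavior of the solution, particularly when $\sigma_0$ has a singular inner factor.

\appendix
\section{Appendix: Proofs}

\subsection{Direct problem}

\begin{proof}[Proof of Lemma~\ref{l:weyl}]
Write $\phi=\binom{\phi_1}{\phi_2}$ with $\phi_1$ scalar. The solutions of \eqref{ric} are the quotients $\phi_2/\phi_1$, and
\begin{equation}\label{flux}
(\phi^\dagger J\phi)_x=2\Im k\,|\phi|^2 .
\end{equation}
Hence a solution with $|m(x_0)|\le1$ exists for all $x>x_0$, and $|m|<1$ there. The solutions with $m(-L)=0$ are bounded, analytic in $k$ and locally equicontinuous in $x$. A subsequence converges as $L\to\infty$ to a solution with $|m|\le1$.

For any such solution $\phi^\dagger J\phi\ge0$, so $\phi$ is square integrable near $-\infty$ by \eqref{flux}. Conversely, if $\phi\ne0$ is square integrable near $-\infty$, then $\phi^\dagger J\phi$ is increasing and integrable there, hence positive. Since $J$ has only one positive eigenvalue, these solutions form a line. This proves uniqueness. Compactness and uniqueness together give continuity in $q$.

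Finally, at $k=i\eta$,
\[
m(x)=\e^{-2\eta(x-x_0)}m(x_0)+\int_{x_0}^x\e^{-2\eta(x-y)}\big(q-(q^\dagger m)m\big)\,dy .
\]
By Cauchy--Schwarz, $m=O(\eta^{-1/2})$ locally uniformly in $x$. So the nonlinear term is $O(|q|/\eta)$. The last claim follows because $2\eta\,\e^{-2\eta y}$, $y>0$, is an approximate identity.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:inv}]
The substitution $x\mapsto-x$ turns the scattering problem into the Dirac system of \cite{Sa}, with $1\times N$ potential $iq^\dagger(-x)$ and Weyl function $m(0,\cdot)$. Theorem~2.1 of \cite{Sa} states that the Weyl function determines a locally square-integrable potential.

A Schur column in $H^2$ has the form $m(k)=\int_0^\infty A(y)\e^{2iky}dy$ with $A\in L^2$. (In the notation of \cite{Sa}, $A=-\Phi_1'$.) Define $\mathcal A_\ell f(x)=\int_0^xA(x-y)f(y)\,dy$ on $L^2(0,\ell)$. Theorem~1.6 of \cite{Sa} states that $m$ is the Weyl function of a locally square-integrable potential, provided that $I-\mathcal A_\ell\mathcal A_\ell^\dagger$ is positive and boundedly invertible for all $\ell>0$.

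The operator $\mathcal A_\ell$ is compact, and its norm is at most one by Plancherel's theorem. If the norm were one, it would be attained at some $f\ne0$. The Fourier transform of $f$ is entire, hence nonzero a.e., so we would have $|m|=1$ a.e.\ on $\R$. This contradicts $m\in H^2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:comp}]
(i) On the gap, $1=|s|\le|n||m|\le1$ a.e. Hence $|m|=|n|=1$ and $n=sm^\dagger$ a.e. The function defined by \eqref{ext} is locally bounded near the gap and has the same boundary values as $m$. Morera's theorem gives the continuation. For $n$, use $n(k^*)=m(k)^\dagger/s(k)^*$.

(ii) The three inequalities define a closed convex set, the classical Lie ball \cite{Hua}. To see the convexity, let $C$ be exterior multiplication by $m$ plus contraction with $n$, acting on the exterior algebra of $\C^N$. Then $C^2=nm$ and $CC^\dagger+C^\dagger C=|m|^2+|n|^2$. So $\|C\|^2$ is the larger root of $y^2-(|m|^2+|n|^2)y+|nm|^2$, and the set is $\{\|C\|\le1\}$. The claim now follows from the Poisson representation.

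(iii) Given a companion $n$, put $r=(|n|^2-|s|^2)/(1-|m|^2)$ on $\Sigma$ and $r=1$ on the gap. Then $|n|^2\le r\le1$, so there is an outer function of modulus $\sqrt r$, and it lies in $\U$. The greatest common inner divisor of the entries of $n$ divides $s$, so it lies in $\U$ too. Let $f$ be the product of these two functions. Then $n/f$ is in the Smirnov class and has norm at most one on $\R$, so it is a Schur row. By (ii), it is a reduced companion.

If $n$ and $\hat n$ are both reduced, then (i) gives $\hat n=hn$ with $h=\hat nm/s$. Equality in \eqref{lie} gives $|h|=1$ a.e.\ on $\Sigma$, and $|h|=1$ on the gap. Thus $h$ is a quotient of coprime inner functions. One divides $\hat n$ and the other divides $n$, so both are constant.
\end{proof}

\subsection{The half-line sum rule}

\begin{lemma}\label{l:res}
Let $F\in H^\infty$ or $F\in H^1$, and suppose that $2\eta F(i\eta)\to\mu\in\R$ as $\eta\to\infty$. Then
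\[
\frac2\pi\lim_{\eta\to\infty}\int_\Sigma\frac{\eta^2}{k^2+\eta^2}\,\omega\Re F\,dk+\frac2\pi\int_{-1}^1W'\Im F\,dk=\mu-(\tau+1/\tau)\Re F(i\kappa).
\]
\end{lemma}

\begin{proof}
For $\eta>\kappa$, the residues at $i\kappa$ and $i\eta$ give
\[
\int_\R\frac{\eta^2}{k^2+\eta^2}\,\omega F\,dk=\frac{\pi\eta^2}{\eta^2-\kappa^2}\Big(\sqrt{1+\eta^2}\,F(i\eta)-\sqrt{1+\kappa^2}\,F(i\kappa)\Big).
\]
Take real parts, using that $\omega$ is real on $\Sigma$ and $\omega=-iW'$ on the gap, and let $\eta\to\infty$.
\end{proof}

\begin{lemma}[Step-by-step sum rule]\label{l:step}
Let $n(x_0,\cdot)$ be a companion of $m(x_0,\cdot)$ with $S<\infty$. Define $n(x,k)$ by the linear equation
\begin{equation}\label{n}
n_x=(nm)q^\dagger-(q^\dagger m)n .
\end{equation}
Then $n(x,\cdot)$ is a companion of $m(x,\cdot)$ with $S<\infty$ for every $x$. It is reduced if $n(x_0,\cdot)$ is. Writing $K(x)$ for the value of $K$ on this pair, we have
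\[
K(x_2)-K(x_1)=\int_{x_1}^{x_2}\rho_\kappa\,dx .
\]
\end{lemma}

\begin{proof}
The coefficient of \eqref{n} is analytic in $k$ and bounded by $2|q|$. Thus $n(x,\cdot)=n(x_0,\cdot)U$, where $U$ and $U^{-1}$ are in $H^\infty$. In particular, the common inner factors do not change. From \eqref{ric} and \eqref{n},
\begin{equation}\label{s}
s_x=2iks+nq-(q^\dagger m)s .
\end{equation}
For real $k$, \eqref{flux} shows that $\phi_1$ never vanishes if $|m(x_0,k)|\le1$. The transfer matrix of the scattering problem is entire in $k$. Therefore $m$, $n$ and $s$ remain analytic across the gap, and their boundary values satisfy the same differential equations for a.e.\ real $k$. For such $k$, both $1-|m|^2$ and $|n|^2-|s|^2$ solve
\begin{equation}\label{y}
y_x=-2\Re(q^\dagger m)\,y .
\end{equation}
On the gap both vanish, so $n=sm^\dagger$. Since $\Im(i/z)=k$ there, \eqref{s} becomes
\begin{equation}\label{sgap}
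s_x=-2i\Im(q^\dagger m-i/z)\,s ,
\end{equation}
and $|s|=|n|=1$ for all $x$. On $\Sigma$, \eqref{y} preserves the condition $|m|<1$, the inequality \eqref{lie}, and equality in it. As $|s|\le|n||m|$, this forces $|n|\le1$. The first two claims, apart from the finiteness of $S$, now follow from Lemma~\ref{l:comp}(ii).

Let $F(k)=\int_{x_1}^{x_2}(q^\dagger m-i/z)\,dx$. Then $F\in H^\infty$, and Lemma~\ref{l:weyl} gives $\mu=\int_{x_1}^{x_2}(|q|^2-1)\,dx$. By \eqref{y} and \eqref{sgap},
\[
\big[-\log(1-|m|^2)\big]_{x_1}^{x_2}=2\Re F\ \text{ on }\Sigma,\qquad
\big[\arg s\big]_{x_1}^{x_2}=-2\Im F\ \text{ on the gap}.
\]
Apply Lemma~\ref{l:res}, with monotone convergence on $\Sigma$ and integration by parts on the gap. The boundary terms vanish because $F$ is bounded and $W(\pm1)=0$. It follows that $S$ is finite at $x_1$ if and only if it is finite at $x_2$, and that
\[
S(x_2)-S(x_1)=\int_{x_1}^{x_2}\big(|q|^2-1-(1+\tau^{-2})b\big)\,dx,\qquad b=\Re(q^\dagger M)-1 .
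\]
Equation \eqref{M} gives
\[
b=\frac{\tau^2(|M|^2-1)}{\tau^2-|M|^2}-\frac\tau2\,\partial_x\log(\tau^2-|M|^2).
\]
Since $|q|^2-1=|q-M|^2+2b-(|M|^2-1)$, the integrand equals $\rho_\kappa-\kappa\,\partial_x\log(\tau^2-|M|^2)$. This proves the formula for $K$.
\end{proof}

\begin{lemma}[Semicontinuity]\label{l:lsc}
Let $m_j\to m$ locally uniformly, with $|m|<1$ in $\C^+$. Let $n_j$ be companions of $m_j$ with $\liminf S(m_j,n_j)<\infty$. Then $m$ has a companion $n$ with $S(m,n)\le\liminf S(m_j,n_j)$.
\end{lemma}

\begin{proof}
Pass to a subsequence that attains the lower limit and along which $n_j\to n$. Then \eqref{lie} holds, $s_j\to s=nm$, and $|s|<1$ in $\C^+$. The boundary values of $m_j$ converge weak-$*$. The function $-\log(1-|m|^2)$ is nonnegative and convex in $m$, so the integral over $\Sigma$ is lower semicontinuous.

For the gap we use spectral averaging. For $|\zeta|=1$, let $\nu_{j,\zeta}$ be the positive measure in the Poisson representation of $\Re[(\zeta+s_j)/(\zeta-s_j)]$. Let $P_j(\zeta)$ be the sum of $W$ over the points of its support in the gap. These are the points where $s_j=\zeta$, so
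\[
\int_{-1}^1W\,d\arg s_j=\int_{|\zeta|=1}P_j(\zeta)\,|d\zeta| .
\]
Define $\nu_\zeta$ and $P(\zeta)$ from $s$ in the same way. Since $\nu_{j,\zeta}\to\nu_\zeta$ vaguely, each neighborhood of a point of $\operatorname{supp}\nu_\zeta$ meets $\operatorname{supp}\nu_{j,\zeta}$ for large $j$. Thus $P\le\liminf P_j$.

By Fatou's lemma, $P(\zeta)<\infty$ for some $\zeta$. The support of $\nu_\zeta$ is then discrete in the gap. So $(\zeta+s)/(\zeta-s)$ is meromorphic across the gap and imaginary on it, which means that $s\in\U$. The displayed identity now holds for $s$ too, and Fatou's lemma completes the proof.
\end{proof}

We also need the following observation. If $\rho_\kappa$ is integrable near $-\infty$, then $q-M$ and $|M|^2-1$ are square integrable there. By \eqref{M}, so is $M_x$. Hence there are $x_j\to-\infty$ and a unit vector $e$ such that
\begin{equation}\label{shift}
M(x_j)\to e,\qquad q(x_j+\cdot)\to e\quad\text{in }L^2_{\loc}(\R).
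\end{equation}

\begin{proof}[Proof of Theorem~\ref{t:half}]
Suppose first that $S(m,n)<\infty$, and let $G(x)=\int_x^0\rho_\kappa$. Lemma~\ref{l:step} and $S\ge0$ give
\[
G(x)=K(0)-K(x)\le C-\kappa\log(\tau^2-|M(x)|^2).
\]
If $G$ were unbounded, then $|M|\to\tau>1$ as $x\to-\infty$, and $-G_x=\rho_\kappa\ge c\,\e^{G/\kappa}$ near $-\infty$ for some $c>0$. The positive function $\e^{-G/\kappa}$ would then have derivative at least $c/\kappa$ on a left half line, which is impossible. So $G$ is bounded.

Take $x_j$ as in \eqref{shift}. Then $m(x_j,\cdot)\to ie/z$. Every companion of $ie/z$ has $K\ge0$, so Lemma~\ref{l:lsc} gives $\liminf K(x_j)\ge0$. Therefore
\begin{equation}\label{ineq}
\int_{-\infty}^0\rho_\kappa\,dx\le K(m,n)\qquad\text{for every companion }n .
\end{equation}

Conversely, suppose that the integral is finite, and take $x_j$ and $e$ as in \eqref{shift}. Let $M_j$ be the continuous function that equals $M$ on $[x_j,0]$, equals $e$ on $(-\infty,x_j-1]$, and is affine in between. With $p=q-M$, equation \eqref{M} reads
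\[
\tau p-(p^\dagger M)M/\tau=M_x+(|M|^2-1)M/\tau .
\]
The left side is a real-linear map of $p$, whose inverse has norm at most $\tau/(\tau^2-|M|^2)$. So $M_j$ solves \eqref{M} for a unique potential $q_j$. By Lemma~\ref{l:weyl}, $M_j/\tau$ is the Weyl function of $q_j$ at $i\kappa$. We have $q_j=q$ on $[x_j,0]$, $q_j=e$ to the left of $x_j-1$, and $q_j-e=O(|M(x_j)-e|)$ in between.

Start from the companion $e^\dagger$ at $x_j-1$ and apply Lemma~\ref{l:step}. The Weyl function $m_j$ of $q_j$ at $x=0$ then has a companion $n_j$ with
\[
K(m_j,n_j)\le\int_{-\infty}^0\rho_\kappa\,dx+o(1).
\]
Since $m_j\to m$, Lemma~\ref{l:lsc} gives a companion of $m$ with $K\le\int_{-\infty}^0\rho_\kappa\,dx$. The reduced companion satisfies the same bound, and \eqref{ineq} turns it into an equality.
\end{proof}

\subsection{Scattering coefficients and discrete spectrum}

\begin{proof}[Proof of Lemma~\ref{l:sigma}]
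The bound on $a$ follows from the arithmetic-geometric mean inequality and
\[
2\Re(1-g)=(1-|m_-|^2)+(1-|m_+|^2)+|m_--m_+^\dagger|^2 .
\]
On the gap, Lemma~\ref{l:comp}(i) gives $n_-n_+=s_-s_+g^*$, so
\[
\sigma=s_-s_+(1-g^*)/(1-g).
\]
Thus $\sigma$ is meromorphic across the gap and unimodular on it, hence analytic there. Since $\Re(1-g)>0$ in $\C^+$, each zero $k_j$ is simple, and $1-g\sim-ic(k-k_j)$ with $c>0$. So $\arg(1-g)$ jumps by $-\pi$ at $k_j$, which proves \eqref{phase}.

At a.e.\ point of $\Sigma$, consider the columns
\[
u=\binom1{m_-},\quad v=\binom{s_-^*}{n_-^\dagger},\quad \hat u=\binom1{m_+^\dagger},\quad \hat v=\binom{s_+}{n_+}.
\]
Then $\sigma=v^\dagger J\hat v/\hat u^\dagger Ju$. We have $v^\dagger Ju=0$ and $u^\dagger Ju=-v^\dagger Jv>0$, and likewise for $\hat u,\hat v$. Rescale each pair and apply one $J$-unitary map to all four vectors. This does not change $\sigma$, and we may assume that
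\[
u=\binom10,\quad v=\binom0e,\quad\hat u=\binom c\beta,\quad\hat v=\binom dy,
\]
with $|e|=1$, $|c|^2=1+|\beta|^2$, $|y|^2=1+|d|^2$ and $c^*d=\beta^\dagger y$. Then $|y|^2\le1+|\beta|^2|y|^2/|c|^2$, so $|y|\le|c|$ and $|\sigma|\le1$. The function $1-g$ is outer, so $\sigma$ is in the Smirnov class. Therefore $\sigma$ is a Schur function.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:disc}]
In $\C^+$ and on the gap we may take $wu=1-g$. Reduced companions do not vanish in $\C^+$. So by \eqref{ext}, at $k^*\in\C^-$ we may take $u=(s_-(k),n_-(k))^\dagger$ and $w=(s_+(k)^*,-n_+(k)^\dagger)$. Then $wu=[(1-g(k))\sigma(k)]^*$, and $1-g(k)\ne0$.
\end{proof}

\subsection{Trace formula}

\begin{lemma}\label{l:limit}
Let $q\in L^2_{\loc}(\R)$, and set $E(q)=\infty$ if $q\notin\X$. Then $\tau^2\int_\R\rho_\kappa\,dx\to E(q)$ as $\kappa\to\infty$.
\end{lemma}

\begin{proof}
Put $p=q-M$, so that $\tau^2\rho_\kappa\ge|\tau p|^2+(|M|^2-1)^2$. Suppose that the integrals are bounded along a sequence $\kappa\to\infty$. Then $M\to q$ in $L^2_{\loc}$, and $M$ is bounded in $L^4_{\loc}$. Hence the last term of \eqref{M} tends to zero in $L^1_{\loc}$. It follows that $\tau p\to q_x$ and $|M|^2-1\to|q|^2-1$ as distributions. Weak lower semicontinuity in $L^2$ gives $E(q)\le\liminf\tau^2\int\rho_\kappa$.

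Now let $q\in\X$, so that $q$ is bounded. At $k=i\kappa$, \eqref{ric} gives $|m|_x\le|q|-2\kappa|m|$. Hence $|m|\le\|q\|_\infty/2\kappa$, and $M$ is bounded uniformly for large $\kappa$. From
\[
p_x=q_x-\tau p+(|q|^2-1-q^\dagger p)M/\tau
\]
we get
\[
|p|_x\le-(\tau-C/\tau)|p|+|q_x|+(C/\tau)\big||q|^2-1\big| .
\]
Since $p$ is bounded, we may integrate from $-\infty$. Young's inequality gives $\limsup\tau\|p\|_2\le\|q_x\|_2$. Also $|M|^2-1=|q|^2-1+O(|p|)$. Thus $\limsup\tau^2\int\rho_\kappa\le E(q)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
For an admissible pair, define
\[
\T_\kappa=\frac2\pi\int_\Sigma\omega\log a\,dk+\frac1\pi\int_{-1}^1W\,d\arg\sigma+2\sum_jW(k_j).
\]
As $\kappa\to\infty$ we have $\kappa^2\omega\uparrow k\lambda$ on $\Sigma$ and $\kappa^2W\uparrow\frac13(1-k^2)^{3/2}$. Therefore
\begin{equation}\label{mono}
4\kappa^2\T_\kappa\uparrow\T .
\end{equation}

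\emph{Step 1: splitting into half lines.} We claim that $F=\log(1-g)\in H^1$. Indeed $g\in H^1$, so $F_r=\log(1-rg)\in H^1$ for $0<r<1$, and $\int_\R F_r\,dk=0$. Since $\Re F_r\le|g|$ and $|\Im F_r|\le\frac\pi2|g|$, the norms $\|F_r\|_{H^1}$ are bounded. The claim follows as $r\to1$.

In particular $\eta F(i\eta)\to0$. Use \eqref{asigma} on $\Sigma$ and \eqref{phase} on the gap, and integrate by parts, noting that $\Im F$ is bounded. Lemma~\ref{l:res} gives
\begin{equation}\label{split}
\T_\kappa=S_-+S_+-(\tau+1/\tau)\log|1-g(i\kappa)| ,
\end{equation}
where $S_\pm$ are the values of $S$ for $m_\pm$ and their reduced companions. Both sides may be infinite. Thus $\T_\kappa<\infty$ if and only if $S_\pm<\infty$.

\emph{Step 2: the regularized trace formula.} Let $q\in L^2_{\loc}(\R)$ have admissible data with $S_\pm<\infty$. We show that
\begin{equation}\label{reg}
\T_\kappa=\int_\R\rho_\kappa\,dx .
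\end{equation}
Transport both reduced companions to the point $x$ by Lemma~\ref{l:step}. The reflections of \eqref{ric}, \eqref{n} and \eqref{s} are
\begin{align*}
\partial_xm_+&=q^\dagger-2ikm_+-(m_+q)m_+,\\
\partial_xn_+&=s_+q-(m_+q)n_+,\\
\partial_xs_+&=q^\dagger n_+-2iks_+-(m_+q)s_+ .
\end{align*}
Consequently both $1-g$ and $s_-s_+-n_-n_+$ solve $y_x=-(q^\dagger m_-+m_+q)y$. For real $k$, the function $(1-|m_-|^2)(1-|m_+|^2)$ solves the same equation as $|1-g|^2$. So $a$, $\sigma$ and the $k_j$ do not depend on $x$, and neither does $\T_\kappa$.

Let $\tilde\rho_\kappa$ be the density of $\tilde q$. Applying \eqref{split} and Theorem~\ref{t:half} at the point $x$ gives
\[
\T_\kappa=\int_{-\infty}^x\rho_\kappa+\int_{-\infty}^{-x}\tilde\rho_\kappa+R(x),
\]
where
\[
R=2c_\kappa-\kappa\log\big[(1-|m_-|^2)(1-|m_+|^2)\big]-(\tau+1/\tau)\log|1-g|
\]
is evaluated at $(x,i\kappa)$. For a constant unit potential we have $a=1$, $\sigma$ is constant and there are no $k_j$. Both integrals vanish as well, so $R=0$ in that case. By \eqref{shift} applied to $\tilde q$, there are $x_j\to+\infty$ such that $q(x_j+\cdot)$ tends to a constant unit vector. Lemma~\ref{l:weyl} then gives $R(x_j)\to0$, which proves \eqref{reg}.

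\emph{Step 3: conclusion.} Let $q\in\X$. By Lemma~\ref{l:limit}, $\rho_\kappa$ and $\tilde\rho_\kappa$ are integrable for large $\kappa$. By Theorem~\ref{t:half}, the data are admissible and $S_\pm<\infty$. Since $\tau/2\kappa\to1$, equations \eqref{mono} and \eqref{reg} and Lemma~\ref{l:limit} give $\T=E(q)$. The map is injective by Lemma~\ref{l:inv}.

Conversely, let $(m_-,m_+)\in\D$. Lemma~\ref{l:inv}, applied on each half line, gives $q\in L^2_{\loc}(\R)$ with these data. By \eqref{mono} and Step~1, $S_\pm<\infty$ for all $\kappa$. So \eqref{reg} holds, and Lemma~\ref{l:limit} gives $E(q)=\T<\infty$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:LT}]
The function $k\mapsto\varepsilon(1/z(k)^*)$ is bounded and harmonic in $\C^+$. It vanishes on $\Sigma$ and equals $\frac83(1-k^2)^{3/2}$ on the gap. Hence
\begin{equation}\label{poisson}
\varepsilon(1/z(k)^*)=\frac4{3\pi}\int_{-1}^1(1-\xi^2)^{3/2}\,\frac{2\Im k}{|\xi-k|^2}\,d\xi .
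\end{equation}
The last fraction is the derivative of the argument of the Blaschke factor with zero $k$. The Blaschke product of $\sigma$ and the function $\sigma_0$ both lie in $\U$. Now use Theorem~\ref{t:main} and Lemma~\ref{l:disc}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:bounds}]
Let $d=m_--m_+^\dagger$ on $\R$. Since $|d|\le2$, Lemma~\ref{l:sigma} gives $\log a\ge|d|^2/4$. Theorem~\ref{t:main} then yields $\int_\R(1+\xi^2)|d|^2d\xi\le C$. The functions $m_-$ and $-m_+^\dagger$ are the orthogonal projections of $d$ onto the Hardy spaces of the two half-planes. This gives the first bound, and also
\[
2\pi i\,k\,m_-(k)=\int_\R\frac{\xi\,d(\xi)}{\xi-k}\,d\xi-\int_\R d(\xi)\,d\xi .
\]
Cauchy--Schwarz gives the second bound for $m_-$. The argument for $m_+$ is the same.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:all}]
Take $m_-=z^{-2}B\,e_1$ and $m_+=z^{-2}e_2^\dagger$. These are admissible, with reduced companions $e_1^\dagger$ and $e_2$. Then $g=0$, $\sigma=z^{-4}B$ and $a\le(1-z^{-4})^{-1}$. So $\T<\infty$, and Theorem~\ref{t:main} provides $q$.

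Suppose that $\sum\varepsilon(z_n)<\infty$, and write $z_n=1/z(\zeta_n)^*$ with $\zeta_n\in\C^+$. By \eqref{poisson}, $\varepsilon(z_n)\ge c\Im\zeta_n/(1+|\zeta_n|^2)$, and the $\zeta_n$ cannot accumulate at a point of the gap. Their Blaschke product $B$ therefore converges and lies in $\U$. It satisfies the integral condition by \eqref{poisson}. This proves sufficiency, and Corollary~\ref{c:LT} gives necessity.
\end{proof}

\subsection{Riemann--Hilbert problem}

\begin{proof}[Proof of Proposition~\ref{p:cauchy}]
Let $q_b$ be a mollification of $q_0$. Then $q_0-q_b\in H^1(\R)$, and $\partial_xq_b$ and $|q_b|^2-1$ lie in every Sobolev space $H^\ell(\R)$. The difference $v=q-q_b$ solves
\[
iv_t+v_{xx}=2(|q_b+v|^2-1)(q_b+v)-\partial_x^2q_b .
\]
For integers $\ell\ge1$ the right side is locally Lipschitz on $H^\ell(\R)$, with norm at most $C_\ell(\|v\|_\infty)(1+\|v\|_{H^\ell(\R)})$. The contraction principle gives local existence, uniqueness, continuous dependence and persistence of regularity. The energy is conserved for smooth $v$ by differentiation, and in general by approximation. It bounds $\|q\|_\infty$, so the solution is global by Gronwall's inequality. Approximating $v(\cdot,0)$ in $H^1(\R)$ by test functions gives the regular solutions.
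\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:rhp}]
The contour $\Gamma$ consists of two Lipschitz graphs, so it is a Carleson contour. We use the following standard facts \cite{Le}. For $f\in L^2(\Gamma)$, the function $\mathcal Cf$ is in the Smirnov class $E^2$ of each of the three regions. The operators $\mathcal C_{\out}$ and $-\mathcal C_{\inn}$ are bounded complementary projections. Steps 1 and 2 follow the usual scheme of a Fredholm alternative and a vanishing lemma \cite{Zhou}.

\emph{Step 1: the index is zero.} The operator in \eqref{sie} is $L_Vf=\mathcal C_{\out}f-(\mathcal C_{\inn}f)V$. The commutator of a Cauchy projection with a compactly supported Lipschitz function is Hilbert--Schmidt. By approximation, its commutator with any continuous function vanishing at infinity is compact. For $0\le r\le1$, the matrix $V_r=I+r(V-I)$ is continuous and tends to $I$ at infinity. It is invertible, since its determinant is $1-r^2g$ on $\Gamma_+$ and the conjugate of this on $\Gamma_-$. Thus $L_{V_r^{-1}}$ inverts $L_{V_r}$ modulo compact operators. Since $L_{V_0}$ is the identity, $L_V$ is Fredholm of index zero.

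\emph{Step 2: the kernel is trivial.} Let $f$ be a row with $L_Vf=0$. Put $H=\mathcal Cf$, and $h=H\e^{i\Theta}$ in $\Omega_0$. Then $H_{\out}=hY\e^{-i\Theta}$ on $\Gamma$. In $\C^+$ we have $YJY=J\Delta$, where $\Delta=\diag(1-g,\,I-m_-m_+)$. Define
\[
\mathcal M=Y\Delta^{-1}Y=YJY^{-1}J .
\]
Given a vector $v$, write $Jv=v_1+v_2$, with $v_1$ a multiple of the first column of $Y$ and $v_2$ in the span of the others. Then
\[
\Re(v^\dagger\mathcal Mv)=v_1^\dagger Jv_1-v_2^\dagger Jv_2 .
\]
So $\Re\mathcal M$ is positive definite wherever $|m_\pm|<1$. This holds in $\C^+$ and a.e.\ on $\Sigma$. Since $m_\pm\to0$ at infinity in $\overline\Omega_+$ and in each half-plane $\Im k\ge\delta>0$, both $\Delta^{-1}$ and $\mathcal M$ are bounded on these sets.

The matrices $\Delta$ and $\Theta$ commute, so on $\Gamma_+$
\[
h(k)\,\mathcal M(k)\,h(k^*)^\dagger=H_{\out}(k)\,\Delta(k)^{-1}H_{\out}(k^*)^\dagger .
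\]
The right side is the boundary value of a function in $E^1(\Omega_+)$, so its integral over $\Gamma_+$ vanishes. For $\delta>0$, Cauchy's theorem between $\R$ and $\Gamma_+$ gives
\[
\int_\R h(k)\,\mathcal M(k+i\delta)\,h(k)^\dagger dk=\int_{\Gamma_+}h(k)\,\mathcal M(k+i\delta)\,h(k^*)^\dagger dk .
\]
(The vertical sides tend to zero along a sequence, because $|h|^2$ is area integrable on $\Omega_0$.) As $\delta\to0$, the right side tends to zero by dominated convergence. Taking real parts and using Fatou's lemma, we find $h=0$ a.e.\ on $\Sigma$. As $h$ is analytic in $\Omega_0$, it vanishes identically. Hence $f=H_{\out}-H_{\inn}=0$, and $L_V$ is invertible.

\emph{Step 3: regular solutions.} Let $q$ be a regular solution of finite energy. We first show that
\begin{equation}\label{high}
m_-=\frac{iq}{2k}+O(k^{-2}),\qquad m_+=-\frac{iq^\dagger}{2k}+O(k^{-2})
\end{equation}
as $k\to\infty$ in $\overline\Omega_+$, uniformly in $x$ and for bounded $t$. Matching powers of $k$ gives $\hat m=\sum_{j=1}^4c_jk^{-j}$, with bounded coefficients and $c_1=iq/2$, which solves \eqref{ric} up to $O(k^{-4})$. Let $m$ solve \eqref{ric}, put $p=m-\hat m$, and suppose that $|p|\le|k|^{-2}$. Then
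\[
p_x=2ikp-(q^\dagger m)p-(q^\dagger p)\hat m+O(k^{-4}).
\]
Both $m$ and $\hat m$ equal $iq/2k+O(k^{-2})$, and $\Re(i/k)>0$. Hence
\[
\Re(p^\dagger p_x)\le(-2\Im k+C|k|^{-2})|p|^2+C|k|^{-4}|p| .
\]
This is negative when $|p|=|k|^{-2}$ and $k\in\overline\Omega_+$ is large. So the solution with $p(-L)=0$ satisfies $|p|\le|k|^{-2}$ for all $x\ge-L$. Letting $L\to\infty$ and using the uniqueness in Lemma~\ref{l:weyl} proves \eqref{high}.

Let $\Phi(x,t,k)$ be the simultaneous solution of \eqref{lax} with $\Phi(0,0,k)=I$. It is entire in $k$, of order at most two, and
\begin{equation}\label{Junit}
\Phi(k^*)^\dagger J\,\Phi(k)=J .
\end{equation}
The coefficients of the time equation are bounded in $x$, so time evolution preserves square integrability on half lines. The first column of $Y$ spans the square-integrable line at one end. The other columns span the $J$-orthogonal complement of the square-integrable line at $k^*$ at the other end. Hence
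\[
\Phi(x,t,k)\,Y(k)=Y(x,t,k)\diag(d_1,d_2),
\]
where $Y(x,t,k)$ is formed from the Weyl functions at $(x,t)$, $d_1$ is a scalar and $d_2$ is an $N\times N$ matrix. Call the lower and upper off-diagonal blocks of $Y(x,t,k)$ respectively $y_1$ and $y_2$. Then
\begin{align*}
\partial_xd_1&=(-ik+q^\dagger y_1)d_1,&
\partial_td_1&=\big(2ik^2-i+i|q|^2-(2kq^\dagger+iq_x^\dagger)y_1\big)d_1,\\
\partial_xd_2&=(ik+qy_2)d_2,&
\partial_td_2&=\big(-2ik^2+i-iqq^\dagger-(2kq-iq_x)y_2\big)d_2 .
\end{align*}
By \eqref{high}, $y_1=iq/2k+O(k^{-2})$ and $y_2=-iq^\dagger/2k+O(k^{-2})$ in both $\overline\Omega_+$ and $\overline\Omega_-$. Therefore $\diag(d_1,d_2)\e^{-i\Theta}=I+O(1/k)$ there.

Define $\Psi=\Phi Y\e^{-i\Theta}$ in $\Omega_\pm$ and $\Psi=\Phi\,\e^{-i\Theta}$ in $\Omega_0$. This function has jump $V$ and equals $I+O(1/k)$ in $\overline\Omega_\pm$. By \eqref{high}, $V=I+O(1/k)$, so $k(\Psi_{\inn}-I)$ is bounded on $\Gamma$. As $\Omega_0$ lies in a horizontal strip, the Phragm\'en--Lindel\"of principle extends this bound to $\Omega_0$. By Cauchy's formula, $\Psi$ solves \eqref{rhp}.

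\emph{Step 4: general data.} Let $q_j\to q$ be as in Proposition~\ref{p:cauchy}, and fix $(x,t)$. By Lemma~\ref{l:weyl} and Corollary~\ref{c:bounds}, $V_j-I\to V-I$ uniformly on $\Gamma$ and weakly in $L^2(\Gamma)$. Hence $L_{V_j}^{-1}\to L_V^{-1}$ in norm, and the solutions of \eqref{sie} converge weakly. So $\Psi_j\to\Psi$ pointwise off $\Gamma$, with a local bound $C\operatorname{dist}(k,\Gamma)^{-1/2}$.

By Step~3, the entire functions $\Phi_j$ therefore converge in $L^1_{\loc}(\C)$, and hence locally uniformly. The limit $\Phi$ is entire, satisfies \eqref{Junit}, and equals $\Psi\e^{i\Theta}$ in $\Omega_0$. The transfer matrices of $q_j(\cdot,t)$ converge to those of $q(\cdot,t)$, so $\Phi_x=(-ikJ+Q)\Phi$. At $k=0$ this is \eqref{rec}.

Passing to the limit also shows that $\Phi(0,t,k)$ maps the line of $\binom1{m_-}$ at time $0$ to the corresponding line at time $t$. Likewise, right multiplication by $\Phi(0,t,k)^{-1}$ maps the line of $(1,-m_+)$ to the one at time $t$. By analytic continuation through the gap, the product $wu$ in Definition~\ref{d:disc} may be taken independent of $t$. On $\Sigma$, the matrix $\Phi$ is $J$-unitary, so it preserves the normalized $J$-product $a$ of the two lines.
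\end{proof}

\end{document}
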